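\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\roman*)}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\sL}{\mathcal L}
\newcommand{\sG}{\mathcal G}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\eps}{\epsilon}
\newcommand{\sv}{\mathsf v}
\newcommand{\sF}{\mathsf F}
\newcommand{\sC}{\mathsf C}
\newcommand{\dd}{\,\mathrm d}

\title{The critical $O(N)$ magnetization on high-dimensional tori:\\ the mean-field limit law and its rate of convergence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
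\maketitle

\begin{abstract}
We consider the nearest-neighbour $O(N)$ model on a $d$-dimensional torus with $n$ sites. For every $N\ge1$ and all sufficiently large $d$, we prove that the magnetization has the quartic limit law of the complete graph, at the critical point and throughout a window of width $n^{-1/2}$. The Wasserstein distance to the limit is at most of order $n^{-1/2+O(1/d)}$. We also determine the susceptibility profile and the height of the two-point plateau. The proof uses no correlation inequalities. It rests on a near-critical covariance bound which is uniform over all external fields.
\end{abstract}

\section{Introduction}
Let $\Lambda:=(\ZZ/L\ZZ)^d$ be the torus of volume $n:=L^d$, and let $P$ be the transition matrix of simple random walk on $\Lambda$. For $N\ge1$ and $\beta\ge0$, the nearest-neighbour $O(N)$ model \cite{Stanley} is the law $\PP_\beta$ of unit vectors $(\sigma_x)_{x\in\Lambda}$ in $\RR^N$ whose density with respect to the uniform product measure is proportional to
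\begin{equation}\label{eq:model}
\exp\Big(\frac\beta2\sum_{x,y\in\Lambda}P(x,y)\langle\sigma_x,\sigma_y\rangle\Big).
\end{equation}
We are concerned with the magnetization $S_n:=\sum_x\sigma_x$ and its rescaling $W_n:=n^{-3/4}S_n$.

Replacing $P(x,y)$ by $1/n$ gives the mean-field model. At its critical point $\beta=N$, the law of $W_n$ converges to the density proportional to $\exp(-a_N|w|^4)$, where $a_N:=N^2/(4N+8)$; see \cite{SG,DN}. Stein's method gives the rate $n^{-1/2}$ when $N=1$ \cite{EL,CS}. Garoni, Perez and Zhou \cite{GPZ} obtained the same rate in Wasserstein distance for all $N\ge2$.

Br\'ezin and Zinn-Justin \cite{BZ} predicted that the quartic law also governs the torus in every dimension $d>4$. Precise conjectures, covering a window of width $n^{-1/2}$ around the infinite-volume critical point, appear in \cite{MPS,LPanS,LParS}. They were proved for the weakly coupled hierarchical $|\varphi|^4$ model in \cite{MPS,PS}. Park \cite{Park} proved the quartic law and the plateau for the weakly coupled $N$-component $|\varphi|^4$ model in $d\ge4$, on tori whose side is a power of a large integer. That result holds at one tuned parameter value, and the window is left there as a conjecture. For the Ising model in $d>4$, Liu, Panis and Slade \cite{LPanS} showed that at $\beta_c-Cn^{-1/2}$ the susceptibility has order $n^{1/2}$ and the magnetization is not asymptotically Gaussian.

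We know of no published proof of the limit law for the model \eqref{eq:model}. The case $N\ge3$, which includes the Heisenberg model, has a further difficulty. The methods that establish mean-field behaviour through lace expansions or differential inequalities \cite{Sakai,BHH,DMPS} use random currents or correlation inequalities, and are confined to $N\le2$.

Our main result proves the conjecture for every $N$ in high dimensions, with a rate. Let $d_W$ denote the Wasserstein distance, the supremum of differences of expectations over $1$-Lipschitz functions.

\begin{theorem}\label{thm:main}
Fix $N\ge1$. There exist $k_0(N)$ and $d_0(N)>2k_0(N)$ such that for each $d\ge d_0$ there are constants
\[
\beta_c=N+O(1/d),\qquad a=a_N+O(1/d),\qquad b=\tfrac12+O(1/d)
\]
with the following property. Fix $\zeta\in\RR$, let $\beta=\beta_c+\zeta n^{-1/2}$, and let $\mu_\zeta$ have density proportional to $\exp(-a|w|^4+b\zeta|w|^2)$ on $\RR^N$. Then, for some $c=c(N,d,\zeta)$ and all large $L$:
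\begin{enumerate}
\item $d_W(\sL(W_n),\mu_\zeta)\le c\,n^{-1/2+k_0/d}$.
\item Each moment of $W_n$ converges to that of $\mu_\zeta$ at the same rate, with $c$ depending also on the moment.
\item For every $x\ne0$,
\[
\Big|\EE\langle\sigma_0,\sigma_x\rangle-n^{-1/2}\int|w|^2\dd\mu_\zeta\Big|\le c\big(|x|^{3-d}+n^{-1+k_0/d}\big).
\]
\end{enumerate}
\end{theorem}

The next result shows that $\beta_c$ is the critical point in both of the usual senses.

\begin{theorem}\label{thm:critical}
Let $d\ge d_0(N)$.
\begin{enumerate}
\item For $\beta<\beta_c$, the limit $\chi(\beta):=\lim_{L\to\infty}\EE|S_n|^2/n$ exists and is finite. Moreover, $\chi(\beta)\sim N/[2b(\beta_c-\beta)]$ as $\beta\uparrow\beta_c$.
\item For every $\beta>\beta_c$, we have $\liminf\EE|S_n/n|^2>0$ as $L\to\infty$ along even integers.
\end{enumerate}
\end{theorem}

\begin{remark}
Theorem~\ref{thm:main}(ii) gives the conjectured profile $\EE|S_n|^2/n\sim n^{1/2}\int|w|^2\dd\mu_\zeta$, and shows that the Binder cumulant at $\beta_c$ tends to its mean-field value. Our argument does not reach the conjectured range $d>4$, and we have not tried to optimise $d_0$ or $k_0$.
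\end{remark}

We introduce the interaction scale by scale, and follow the cumulants along the diffusion associated with Polchinski's equation \cite{Pol,BBD}, which is a form of stochastic localization \cite{Eldan}. This requires a covariance bound valid for all external fields. For Ising spins such a bound follows from the inequality of Ding, Song and Sun \cite{DSS}. We obtain one for all $N$ by a continuity argument, similar in outline to those used with the lace expansion. A covariance bound implies polynomial bounds on all cumulants. In the flow of the Legendre transform \cite{Wet}, these are outweighed by the decay of the heat kernel. The covariance is then a small perturbation of the resolvent of a killed random walk, and this improves the original bound.

Section~\ref{sec:reg} defines the regularised model and states the main estimate, Theorem~\ref{thm:key}. Section~\ref{sec:rates} deduces Theorems~\ref{thm:main} and~\ref{thm:critical} from it. Section~\ref{sec:flow} develops the flow equations, and Section~\ref{sec:key} proves Theorem~\ref{thm:key}. The random walk estimates are proved in Section~\ref{sec:rw}, and the appendix proves one proposition from Section~\ref{sec:reg}.

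\subsection{Notation}
For $x\in\Lambda$, let $|x|$ and $|x|_1$ be the Euclidean and $\ell^1$ distances to the origin. We write $(\cdot,\cdot)$ for the inner product on $(\RR^N)^\Lambda$. Scalar matrices indexed by $\Lambda$ act componentwise, and functions on $\Lambda$ are identified with diagonal matrices. A \emph{kernel} is a translation-invariant scalar matrix $k$, and $\hat k$ is its row sum. The largest absolute entry of a matrix $M$ is $\|M\|_{\max}$. We set $T_u:=e^{-u(1-P)}$ and $\bar t:=t\vee1$. A dot denotes a time derivative.

Constants $c,C$, and those implicit in $O(\cdot)$, depend only on $N$ and on the order of any derivatives involved. Constants written $C_0$ are, in addition, independent of the parameters $\delta$ and $K$ introduced below. Constants $C_d$ may depend on $d$, and on a fixed $\zeta$ or $\beta$. We write $O^*(x)$ for a quantity bounded by $C_dL^Cx$; note that $L^C=n^{C/d}$. Throughout, $d$ is large in terms of $N$, and $L\ge9$.

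\section{The regularised model}\label{sec:reg}
From now on spins have length $\sqrt N$, and $\beta$ denotes $1/N$ times its former value. The Gibbs weight is still $\exp(\frac\beta2(\sigma,P\sigma))$, and a uniform spin has identity covariance.

Let $\delta\in(0,1/4)$ be a small constant, to be fixed in Section~\ref{sec:key} in terms of $N$, and put $\eps_t:=\delta/\bar t$. For $0\le\beta\le 1+\delta/2$ define
\[
R_t:=2\delta\int_t^{2t}P^4T_u\,\frac{\dd u}{u^2},\quad Q_t:=\beta P-R_t\quad(t\ge1),\qquad\qquad Q_t:=tQ_1\quad(0\le t\le1).
\]
For $t>1$ we have $\hat R_t=\eps_t$, and both $R_t$ and $\dot Q_t=\delta t^{-2}P^4(2T_t-T_{2t})$ are positive semidefinite.

Given a field $h\in(\RR^N)^\Lambda$ and a dilution $\eta\in[0,1]^\Lambda$, let $\PP_{t,h,\eta}$ have density proportional to
\[
\exp\big(\tfrac12(\sigma,\eta Q_t\eta\,\sigma)+(h,\sigma)\big).
\]
We omit $\eta$ when $\eta\equiv1$. Let $\Omega_t(h)$ be the logarithm of the normalising constant, and let $\kappa_j:=\nabla_h^j\Omega_t$ be the cumulant tensors. We write $m:=\kappa_1$ and $\Sigma:=\kappa_2$.

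To measure these tensors, put $\alpha:=10^{-4}\delta$ and
\[
w_t(x):=\exp\big(\alpha|x|_1/\bar t+\alpha|x|/\sqrt{\bar t}\,\big).
\]
This weight is submultiplicative in $x$ and nonincreasing in $t$. Consider a tensor $X$ with $j\ge1$ indices, each consisting of a site $x_i$ and possibly a spin component. Define
\[
\|X\|_t:=\max_{1\le i\le j}\ \max_{\text{index }i}\ \sum_{\text{other indices}}|X|\,\max_{p,q}w_t(x_p-x_q).
\]
For $j=1$ this is the supremum norm. We use two rules.
\begin{itemize}
\item[(N1)] If several tensors are contracted in a connected pattern, leaving at least one free index, then the norm of the result is at most the product of their norms.
\item[(N2)] If $X$ has at least three indices and two are contracted with a matrix $M$, then $\|\tr[MX]\|_t\le\|M\|_{\max}\|X\|_t$.
\end{itemize}
Rule (N2) is immediate. For (N1), take a spanning tree of the pattern rooted at the fixed index and sum from the leaves. The remaining contractions only restrict the sums.

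\begin{lemma}\label{lem:kernels}
\begin{enumerate}
\item We have $\|Q_t\|_t\le C_0$ and $\|\dot Q_t\|_t\le C_0\bar t^{-2}$. Also $Q_t=\hat Q_tP+(1-P)V_t$ for a kernel with $\|V_t\|_t\le C_0\delta$. The same holds on $\ZZ^d$.
\item We have $\|R_1\|_{\max}\le Cd^{-2}$. For each $k$, all $d$ large in terms of $k$, and $1<t\le L^3$,
\[
T_t(0,0)\le C_kt^{-k},\qquad\|\dot Q_t\|_{\max}\le C_kd^{-2}t^{-k},\qquad\|\dot Q_t\|_{\max}\le C_dt^{-2}(t^{-d/2}+L^{-d}).
\]
\end{enumerate}
\end{lemma}

For $t\ge1$, let $n\chi_t$ and $n\chi_t^{(4)}$ be the second and fourth cumulants of the first component of $S_n$ under $\PP_{t,0}$. The running mass and coupling are
\[
r_t:=\chi_t^{-1}-\eps_t,\qquad g_t:=-\frac{\chi_t^{(4)}}{24\chi_t^4}.
\]
We call $(t,\beta)$ \emph{admissible} if $0\le t\le L^3$, $0\le\beta\le1+\delta/2$, and $r_s\ge-\eps_s/2$ for all $1<s\le t$. This condition concerns only $h=0$ and $\eta\equiv1$, but it controls every $h$ and $\eta$.

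\begin{theorem}\label{thm:key}
There is $\delta=\delta(N)$ such that the following hold for large $d$ and every admissible $(t,\beta)$.
\begin{enumerate}
\item For all $h$ and $\eta$, we have $\|\Sigma\|_t\le C\bar t$, and $\|\kappa_j\|_t+\|\nabla_\eta\kappa_j\|_t\le C\bar t^{\,C}$ for $2\le j\le6$.
\item If $t\ge1$, then $|\partial_\beta^2r_t|+|\partial_\beta g_t|\le C$ and
\[
r_t=1-\beta+O(1/d),\qquad\partial_\beta r_t=-1+O(1/d),\qquad g_t=\frac1{4N+8}+O(1/d).
\]
\item If $t>1$, then $|\dot r_t|+|\dot g_t|\le Ct^C\|\dot Q_t\|_{\max}$.
\item Let $t\ge1$, $\beta\ge\eps_t$ and $\eta\equiv1$. If the field is constant, of length $h\ge0$, and the mean spin has length $m$, then $h\ge(r_t+\eps_t)m+cm^3$.
\end{enumerate}
\end{theorem}

We also need two consequences, which are proved in the appendix.

\begin{proposition}\label{prop:clt}
Let $L$ be large and $(L^3,\beta)$ admissible. Then the following hold under $\PP_{L^3,h}$, uniformly in $h$.
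\begin{enumerate}
\item The entries of the block $\Sigma(0,x)$ are bounded by $C_d|x|^{3-d}$ for $x\ne0$.
\item The Wasserstein distance from $S_n$ to the Gaussian with the same mean and covariance is $O^*(n^{1/4})$.
\end{enumerate}
\end{proposition}

\section{Rates of convergence on the torus}\label{sec:rates}
We first locate the critical point, and then integrate the constant Fourier mode. In this section $L$ is large, and a quantity is \emph{negligible} if it tends to zero faster than every power of $L$.

\subsection{The critical point}
If $(t,\beta)$ is admissible, then Theorem~\ref{thm:key}(iii) and Lemma~\ref{lem:kernels} give
\begin{equation}\label{eq:drift}
|r_s-r_t|\le\eps_s/100,\qquad1\le s\le t.
\end{equation}
Fix $t\in[1,L^3]$. By Theorem~\ref{thm:key}(ii) and continuity in time, $(t,0)$ is admissible. Suppose $(t,\beta)$ is admissible and $r_t\ge-\eps_t/3$. Then \eqref{eq:drift} gives $r_s>-\eps_s/2$ for all $s\in[1,t]$, and $\beta\le1+\delta/3+O(1/d)$. Hence nearby values of $\beta$ are also admissible.

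Admissibility is a closed condition. There is therefore an interval $I_t=[0,\beta_t^+]$ of admissible values on which $r_t$ decreases to $-\eps_t/3$, with slope in $[-1.1,-0.9]$. Its zero $\beta_t$ satisfies
\begin{equation}\label{eq:room}
\beta_t^+-\beta_t\ge\eps_t/4.
\end{equation}
We write $r^L,g^L,I^L,\beta^L$ for these objects at $t=L^3$.

\begin{lemma}\label{lem:local}
If $L\le L'\le2L$ and $\beta\in I^L\cap I^{L'}$, then $|r^L-r^{L'}|+|g^L-g^{L'}|=O^*(1/n)$.
\end{lemma}
\begin{proof}
Let $t=L^2/(\log L)^4$. By Theorem~\ref{thm:key}(iii) and the last bound of Lemma~\ref{lem:kernels}, on either torus $r$ and $g$ change by $O^*(1/n)$ after time $t$. Since $\chi_t\ge1/2$, it suffices to show that $\chi_t$ and $\chi_t^{(4)}$ differ negligibly between the two tori.

These quantities are sums of entries of $\kappa_2$ and $\kappa_4$ with one index at the origin. Let $B:=\{x:\max_i|x_i|\le L/4\}$. Outside $B$ we have $w_t\ge\exp(\alpha(\log L)^2/4)$. By Theorem~\ref{thm:key}(i), the terms with an index outside $B$ are negligible, and so is the effect of lowering $\eta$ from $1$ to $\mathbf 1_B$.

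With $\eta=\mathbf 1_B$, both models are models on $B$. Their couplings are periodisations of the same kernel on $\ZZ^d$, so they differ only through displacements of length at least $L/2$. By Lemma~\ref{lem:kernels}(i) the two Hamiltonians differ negligibly. Hence so do their cumulants.
\end{proof}

\begin{lemma}\label{lem:crit}
There exist $\beta_*=1+O(1/d)$, $b_*=1+O(1/d)$ and $g_*=(4N+8)^{-1}+O(1/d)$ such that $\beta^L\to\beta_*$ and the following hold.
\begin{enumerate}
\item If $\beta=\beta_*+\zeta n^{-1/2}$, then $\beta\in I^L$ and
\[
\sqrt n\,r^L(\beta)=-b_*\zeta+O^*(n^{-1/2}),\qquad g^L(\beta)=g_*+O^*(n^{-1/2}).
\]
\item If $\beta<\beta_*$, then $r^L(\beta)$ has a limit $r(\beta)>0$, and $r(\beta)\sim b_*(\beta_*-\beta)$ as $\beta\uparrow\beta_*$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $L\le L'\le2L$. The smaller of $\beta^L,\beta^{L'}$ lies in $I^L\cap I^{L'}$, so Lemma~\ref{lem:local} gives $\beta^L-\beta^{L'}=O^*(1/n)$. The function $r^L-r^{L'}$ is $O^*(1/n)$ on that interval and has bounded second derivative. Its first derivative is therefore $O^*(n^{-1/2})$.

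Summing over dyadic scales, $\beta^L$ and $g^L(\beta^L)$ converge to limits $\beta_*$ and $g_*$ with error $O^*(1/n)$. Likewise $-\partial_\beta r^L(\beta^L)$ converges to a limit $b_*$ with error $O^*(n^{-1/2})$, and $r^L(\beta)$ converges for each $\beta<\beta_*$.

The window lies in $I^L$ by \eqref{eq:room}, since $n^{-1/2}\ll L^{-3}$. Both parts now follow from Theorem~\ref{thm:key}(ii), by Taylor expansion around $\beta^L$.
\end{proof}

\subsection{The constant mode}
For admissible $(t,\beta)$ with $t\ge1$ we drop the subscript $t$. For $y\in\RR^N$ define
\[
\Psi(y):=\frac\eps2|y|^2-\frac1n\log\EE_{t,0}\,e^{\eps\langle y,S_n\rangle}.
\]
This function is radial. Its gradient is $\eps(y-\bar m(y))$, where $\bar m(y)$ is the mean spin in the constant field $\eps y$. Put $\psi:=\eps r/(\eps+r)$. By Theorem~\ref{thm:key}(i) and Taylor's theorem, for all $y$,
\begin{equation}\label{eq:taylor}
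\Psi(y)=\tfrac12\psi|y|^2+g(\eps\chi)^4|y|^4+O(t^C|y|^6),\qquad\nabla\Psi(y)=\psi y+O(t^C|y|^3).
\end{equation}

Now take $t=L^3$. On the orthogonal complement of the constants we have $1-P\ge c/(dL^2)$, so $R_t$ has negligible norm there. Up to a density which differs negligibly from $1$, we may therefore replace $\PP_\beta$ by the measure proportional to $e^{\eps|S_n|^2/2n}\,\PP_{t,0}$. We do so from now on when $t=L^3$.

As in the mean-field analysis of \cite{EN}, let $Z$ be an independent standard Gaussian vector and set
\begin{equation}\label{eq:Y}
Y:=S_n/n+(\eps n)^{-1/2}Z.
\end{equation}
Completing the square shows that $Y$ has density proportional to $e^{-n\Psi}$. Given $Y$, the spins have law $\PP_{t,h}$ with $h\equiv\eps Y$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\beta=\beta_*+\zeta n^{-1/2}$, and let $p$ be the probability density proportional to $\exp(-g_*|x|^4+b_*\zeta|x|^2/2)$. Undoing the rescaling of the spins turns $p$ into $\mu_\zeta$, with $\beta_c=N\beta_*$, $a=N^2g_*$ and $b=b_*/2$.

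The vector $X:=n^{1/4}Y$ has a density $p_X$ proportional to $e^{-U}$, where $U(x):=n\Psi(n^{-1/4}x)$. By \eqref{eq:taylor} and Lemma~\ref{lem:crit},
\[
U(x)=g_*|x|^4-\tfrac12b_*\zeta|x|^2+O^*(n^{-1/2}),\qquad|x|\le\log n.
\]
To control the tails, regard $y\ge0$ and $m=\bar m(y)\ge0$ as radial variables. Theorem~\ref{thm:key}(iv) gives $\eps y\ge(\eps+r)m+cm^3$. Hence $m\le2y$ and $\Psi'(y)\ge rm+cm^3$. If $m\le y/2$, we also have $\Psi'(y)\ge\eps y/2$. In all cases,
\[
\Psi'(y)\ge\min\{\eps y/2,\ cy^3-2|r|y\}.
\]
It follows that $U'(x)\ge x$ for $x\ge C_d$, so the region $|x|>\log n$ is negligible. For each fixed $j$ we obtain
\begin{equation}\label{eq:density}
\int(1+|x|)^j\,|p_X(x)-p(x)|\dd x=O^*(n^{-1/2}),
\end{equation}
where only the prefactor $C_d$ depends on $j$.

By \eqref{eq:Y}, $X=W_n+\sqrt\theta Z$ with $\theta=n^{-1/2}/\eps=O^*(n^{-1/2})$. Thus $\EE q(W_n)=\EE(e^{-\theta\Delta/2}q)(X)$ for every polynomial $q$. Part (ii) follows from \eqref{eq:density}.

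Next, \eqref{eq:taylor} gives
\begin{equation}\label{eq:mean}
n^{1/4}\bar m(Y)=X+O^*(n^{-1/2})(|X|+|X|^3).
\end{equation}
Conditioning on $Y$, we have $\EE\langle\sigma_0,\sigma_x\rangle=\EE|\bar m(Y)|^2+\EE\tr\Sigma(0,x)$. Part (iii) follows from \eqref{eq:density}, \eqref{eq:mean} and Proposition~\ref{prop:clt}(i).

For Part (i), Theorem~\ref{thm:key}(i) shows that the conditional covariance of $S_n/\sqrt n$ given $Y$ is $\chi+O^*(|Y|^2)$. Its square root is therefore $\sqrt\chi+O^*(|Y|)$. Apply Proposition~\ref{prop:clt}(ii) conditionally on $Y$ and use \eqref{eq:mean}. With $Z'$ a standard Gaussian independent of $X$, this yields
\[
d_W\big(\sL(W_n),\sL(X+\sqrt\chi\,n^{-1/4}Z')\big)=O^*(n^{-1/2}).
\]
By \eqref{eq:density} we may replace the law of $X$ by $p$. Finally, by the heat equation and integration by parts, convolving $p$ with a Gaussian of variance $\theta'$ moves it by at most $\frac12\theta'\int|\nabla p|$ in $d_W$. Here $\theta'=\chi n^{-1/2}=O^*(n^{-1/2})$, which proves Part (i).
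\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:critical}]
The case $\beta=0$ is trivial. Fix $0<\beta<\beta_*$ and take $t=L^3$. Theorem~\ref{thm:key}(iv) gives $\Psi'(y)\ge\psi y$. Together with \eqref{eq:taylor}, this shows that $0\le\Psi(y)-\frac12\psi|y|^2=O^*(|y|^4)$. Hence $n\EE|Y|^2=N/\psi+O^*(1/n)$. Since $1/\psi=1/r+1/\eps$, equation \eqref{eq:Y} gives $\EE|S_n|^2/n\to N/r(\beta)$. Part (i) follows from Lemma~\ref{lem:crit}(ii).

For Part (ii) we use the infrared bound \cite{FSS}. For even $L$, it states that a normalised nonconstant eigenvector $\xi$ of $P$, with eigenvalue $\lambda$, satisfies $\EE_\beta|\sum_x\xi_x\sigma_x|^2\le N/[\beta(1-\lambda)]$. Summing over $\xi$ gives long-range order whenever $\beta$ exceeds the Green function of $\ZZ^d$ at the origin, which is $1+O(1/d)$. It therefore suffices to treat $0<\beta-\beta_*\le c$ for a small $c=c(N)$.

Define $t$, independent of $L$, by $\eps_t=8(\beta-\beta_*)$. By \eqref{eq:drift} we have $|\beta_t-\beta^L|\le\eps_t/90$. So for large $L$, \eqref{eq:room} gives $\beta\in I_t$, and $r_t\le-\eps_t/16$. By \eqref{eq:taylor}, $\inf\Psi\le-ct^{-C}$. Jensen's inequality and $R_t\ge0$ now yield
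\[
\tfrac12\EE_\beta(\sigma,R_t\sigma)\ge\log\EE_{t,0}\,e^{(\sigma,R_t\sigma)/2}\ge\log\EE_{t,0}\,e^{\eps_t|S_n|^2/2n}\ge-n\inf\Psi\ge cnt^{-C}.
\]
Since $R_t\le\eps_tT_t$, the infrared bound shows that the nonconstant modes contribute at most
\[
\frac{N\eps_t}\beta\int_t^\infty T_u^{\ZZ^d}(0,0)\dd u+o(1)\le C_kt^{-k}+o(1)
\]
to $\EE_\beta(\sigma,R_t\sigma)/n$. Take $k>C$, and then take $t$ large in terms of $N$. The remaining term $\eps_t\EE_\beta|S_n/n|^2$ is then bounded away from zero.
\end{proof}

\section{SDEs and flow equations}\label{sec:flow}
Write $\widetilde Q_t:=\eta Q_t\eta$. If this matrix is varied in a symmetric direction $M$ at fixed $h$, then $\Omega$ varies by $\frac12\tr[M\Sigma]+\frac12(m,Mm)$. Differentiating in $h$, the variation of $\kappa_j$ is
\begin{equation}\label{eq:variation}
\tfrac12\tr[M\kappa_{j+2}]+\tfrac12\sum_{I\subseteq\{1,\dots,j\}}\kappa_{|I|+1}\,M\,\kappa_{j-|I|+1},
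\end{equation}
where $I$ lists the free indices carried by the first factor.

\subsection{The Polchinski diffusion}
Let $\Gamma_t:=\eta\dot Q_t\eta+\|\dot Q_t\|_\op\mathbf 1_{t<1}$, which is positive semidefinite. The added multiple of the identity does not affect the measure, because spins have fixed length. With $\mathrm L_t:=\frac12\tr[\Gamma_t\nabla_h^2]+(m_t,\Gamma_t\nabla_h)$, equation \eqref{eq:variation} becomes
\begin{equation}\label{eq:polchinski}
\dot\kappa_j=\mathrm L_t\kappa_j+q_j,\qquad q_j:=\tfrac12\sum_{\emptyset\ne I\subsetneq\{1,\dots,j\}}\kappa_{|I|+1}\,\Gamma_t\,\kappa_{j-|I|+1}.
\end{equation}
For fixed $t$, consider the stochastic differential equation
\begin{equation}\label{eq:sde}
\mathrm dX_u=\Gamma_{t-u}\,m_{t-u}(X_u)\dd u+\Gamma_{t-u}^{1/2}\dd B_u,\qquad X_0=h.
\end{equation}
For fixed $L$, the cumulants and all their $h$-derivatives are bounded. Hence \eqref{eq:sde} is well posed, and It\^o's formula gives
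\begin{equation}\label{eq:duhamel}
\kappa_{j,t}(h)=\EE\,\kappa_{j,t_0}(X_{t-t_0})+\int_{t_0}^t\EE\,q_{j,s}(X_{t-s})\dd s,\qquad0\le t_0\le t.
\end{equation}

Let $K\ge2N$ be a constant, to be fixed in Section~\ref{sec:key}. Call $t\le L^3$ \emph{regular} if, for all $s\le t$ and all $h,\eta$, the matrix $J_s:=(1+\widetilde Q_s\Sigma_s)^{-1}$ exists and
\begin{equation}\label{eq:regular}
\|\Sigma_s\|_s\le K\bar s,\qquad\|J_s\|_s\le K.
\end{equation}

\begin{lemma}\label{lem:cumulants}
If $t$ is regular, then $\sup_{h,\eta}\|\kappa_{j,t}\|_t\le C\bar t^{\,C}$ for each fixed $j\ge1$.
\end{lemma}
\begin{proof}
The cases $j=1,2$ are immediate. Let $j\ge3$ and $k_j(s):=\sup_{h,\eta}\|\kappa_{j,s}\|_t$ for $s\le t$. At time zero the spins are independent and bounded, so $k_j(0)\le C$. By \eqref{eq:duhamel}, (N1) and Lemma~\ref{lem:kernels}(i),
\[
k_j(s)\le C+C\int_0^s\Big(\frac{Kk_j(u)}{\bar u}+\sum_{i=3}^{j-1}k_i(u)k_{j+2-i}(u)\Big)\dd u.
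\]
The claim follows from Gr\"onwall's lemma and induction on $j$.
\end{proof}

\subsection{The Legendre transform}
Let $t$ be regular. The map $h\mapsto\varphi:=h+\widetilde Q_tm_t(h)$ has invertible derivative $J^{-1}$ and differs from the identity by a bounded map. It is therefore a diffeomorphism. From here on $\nabla$ means $\nabla_\varphi$, and derivatives are taken at fixed $\varphi$ unless stated otherwise. Define
\[
F_t(\varphi,\eta):=\Omega_t(h)+\tfrac12(m,\widetilde Q_tm).
\]
Direct differentiation gives $\nabla F=m$, and so $\nabla^2F=\Sigma J$ and $J=1-\widetilde Q\nabla^2F$. Put $\sF:=\eta(\nabla^2F)\eta$ and $\sC:=\eta\Sigma\eta$. Then
\begin{equation}\label{eq:dyson}
\Sigma=\nabla^2F+(\nabla^2F)\widetilde Q\,\Sigma,\qquad\sC=\sF+\sF Q\,\sC.
\end{equation}
At fixed $\varphi$ we have $\dot h=-\eta\dot Q\eta\,m-\widetilde Q\dot m$. The terms containing $m$ therefore cancel in $\dot F$, leaving a version of Wetterich's equation \cite{Wet}:
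\begin{equation}\label{eq:wetterich}
\dot F_t=\tfrac12\tr[\dot Q_t\sC_t].
\end{equation}

The initial condition is $F_0=\sum_xf(\varphi_x)$, where $f$ is the log-Laplace transform of one uniform spin. It is even, its derivatives are bounded, and $\partial_1^4f(0)=-6/(N+2)$. The Hessian $v:=\nabla^2f$ is positive semidefinite, with $v(0)=1$.

The product formula for Bessel functions \cite[\S15.41]{Watson} gives $e^{f(h)}=\prod_k(1+|h|^2/c_k)$, with $c_k>0$ and $\sum_k2/c_k=1$. Regard $f$ as a function of the radius $\phi$. Then $f''(\phi)\le f'(\phi)/\phi$, and so
\begin{equation}\label{eq:single}
\|v(h)\|_\op\le\frac{f'(\phi)}\phi=\sum_k\frac2{c_k+\phi^2}\le1-c(\phi^2\wedge1),\qquad\phi=|h|.
\end{equation}
Let $\sv$ be the block-diagonal matrix with blocks $\sv_x:=\eta_x^2v(\varphi_x)$, and put $\rho_x:=1-\|\sv_x\|_\op\in[0,1]$. By \eqref{eq:single} and evenness,
\begin{equation}\label{eq:rho}
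(1-\eta_x)+(|\varphi_x|^2\wedge1)+\|1-\sv_x\|_\op\le C_0\rho_x.
\end{equation}

\begin{lemma}\label{lem:tame}
Let $t$ be regular, and let $\partial$ be a derivative of fixed order in $(\varphi,\eta,\beta)$. Then $\|\partial\Sigma_t\|_t\le C\bar t^{\,C}$. The same bound holds for $\nabla_\eta\kappa_j$ at fixed $h$. If $\partial$ contains a $\varphi$-derivative, then
\begin{equation}\label{eq:small}
\|\partial\dot F_t\|_t\le Ct^C\|\dot Q_t\|_{\max}\quad(t>1),\qquad\qquad\|\partial(F_t-F_0)\|_t\le C/d.
\end{equation}
\end{lemma}
\begin{proof}
Consider finite sums of connected contractions of the tensors $\kappa_j$, $J$, $\widetilde Q$ and the derivatives of $\widetilde Q$. By (N1), \eqref{eq:regular} and Lemma~\ref{lem:cumulants}, each has norm at most $C\bar t^{\,C}$.

This class is closed under differentiation. A derivative in $h$ raises the order of a cumulant. A derivative in $\eta$ or $\beta$ at fixed $h$ is given by \eqref{eq:variation}, and $\partial J=-J\,\partial(\widetilde Q\Sigma)J$. To change variables we use $\nabla_\varphi h=J$. For a variation $M$ of $\widetilde Q$, the variation of $h$ at fixed $\varphi$ is $-J(Mm+\widetilde Qm')$, where $m'$ is the variation of $m$ at fixed $h$. This proves the first two claims.

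The first bound in \eqref{eq:small} now follows from \eqref{eq:wetterich} and (N2). For times below $1$, the entries of $\dot Q=\beta P-R_1$ and of $\partial_\beta\dot Q$ are $O(1/d)$. Integrating in time, and using Lemma~\ref{lem:kernels}(ii) with $k$ large, gives the second bound.
\end{proof}

Derivatives in $\beta$ will be used only where regularity is known in a neighbourhood of $\beta$. Only finitely many orders of derivative occur, so one choice of $k$, and hence of $d_0$, serves throughout.

The bound $C/d$ is not small enough for the resolvent estimates, which lose a factor $d^{3/2}$. We therefore extract the leading correction, which is the Onsager term of \cite{TAP}:
\[
O_t:=\frac{\beta^2(t\wedge1)^2}4\sum_{x,y}P(x,y)^2\tr[\sv_x\sv_y],\qquad\Phi_s:=\dot F_s-\dot O_s.
\]

\begin{lemma}\label{lem:onsager}
If $s$ is regular and $\partial$ is one of $\nabla^2$, $\nabla^4$, $\nabla_\eta\nabla^2$, then $\|\partial\Phi_s\|_s\le Cd^{-2}\bar s^{-5}$.
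\end{lemma}
\begin{proof}
For $s>1$ this is \eqref{eq:small} together with Lemma~\ref{lem:kernels}(ii). Let $s<1$, so that $\dot F_s=\frac\beta2\tr[P\sC]-\frac12\tr[R_1\sC]$. By \eqref{eq:dyson},
\[
\sC=\sF+\sF Q\sF+\sF Q\sF Q\,\sC.
\]
In $\tr[P\sC]$ substitute this identity, along with $Q=s\beta P-sR_1$ and $\sF=\sv+(\sF-\sv)$.

Any term containing $R_1$ has derivatives of norm $O(d^{-2})$, by (N2) with $M=R_1$. The same holds for any term containing $\sF-\sv$, by \eqref{eq:small} and (N2) with $M=P$. The remaining terms are
\[
\tr[P\sv]+s\beta\tr[P\sv P\sv]+s^2\beta^2\tr[P\sv P\sv P\sC].
\]
The first vanishes, and $\beta/2$ times the second is $\dot O_s$.

Derivatives of $\sv$ are bounded and supported on single sites. A derivative of the third term is thus bounded by sums of expressions
\[
P(y,x_1)P(x_1,x_2)P(x_2,x)\,|\partial'\sC(x,y,\dots)|,
\]
with each of the other free indices at $x_1$ or $x_2$. We have $P^2(x,x)=1/(2d)$, while the other entries of $P^2$ and all entries of $P^3$ are $O(d^{-2})$.

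If the index fixed in the norm belongs to $\partial'\sC$, the bound on $P^3$ gives $O(d^{-2})$. Otherwise it lies at $x_1$, say. We must then bound $\sum_{x,y}P(x_1,y)P^2(x_1,x)k(x,y)$, where $k\ge0$ has bounded row and column sums. The terms with $x=x_1$ contribute at most $C\,P^2(x_1,x_1)\|P\|_{\max}$. The others contribute at most $C\max_{x\ne x_1}P^2(x_1,x)$. Both are $O(d^{-2})$.
\end{proof}

\section{Proof of Theorem~\ref{thm:key}}\label{sec:key}
For a matrix $X$ with $N\times N$ blocks, define the row norm
\[
|X|_t:=\max_x\sum_y\|X(x,y)\|_\op\,w_t(x-y).
\]
It is submultiplicative. On symmetric matrices it is equivalent to $\|\cdot\|_t$, with constants depending only on $N$.

The next proposition, proved in Section~\ref{sec:rw}, treats $\rho$ as a killing rate. It says that the walk can absorb small nonlocal perturbations which are generated by $\rho$, with bounds that do not grow with $t$.

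\begin{proposition}\label{prop:resolvent}
Let $0\le s\le t$ and $-\frac12\le\lambda\le1-\eps_t/4$. Let $\sv$ and $\rho$ be as in \eqref{eq:rho}, and put $G:=(1-\lambda\sv P)^{-1}$.
\begin{enumerate}
\item We have $|G|_t\le C_0/\eps_t$ and $|G(1-P)|_t+|G(1-\sv)|_t\le C_0$.
\item If $\sum_y\|H(x,y)\|_\op w_t(x-y)\le\rho_x+(P\rho)_x$ for all $x$, then $|GH|_t\le C_0$.
\item If the kernel $k$ is invariant under permutations and reflections of the coordinates, then $|G(k-\hat k)|_t\le Cd\,\bar s^3\|k\|_s$.
\item If $\|H(x,y)\|_\op\le\sum_zY(x,y,z)\rho_z$ with $Y\ge0$, then $|GH|_t\le Cd^{3/2}\bar s^2\|Y\|_s$.
\end{enumerate}
\end{proposition}

To apply Part (iv), we need the effect of a large field at one site to saturate. This is the reason for introducing the dilution $\eta$.

\begin{lemma}\label{lem:saturate}
Let $s$ be regular, and put $H_s(\varphi,\eta):=\eta\,\nabla^2\Phi_s(\varphi,\eta)\,\eta$. For each $(\varphi,\eta)$, the matrix $H_s(\varphi,\eta)-H_s(0,1)$ satisfies the hypothesis of Proposition~\ref{prop:resolvent}(iv) with $\|Y\|_s\le Cd^{-2}\bar s^{-5}$.
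\end{lemma}
\begin{proof}
Let $E:=\{z:|\varphi_z|>1\}$, and obtain $\varphi',\eta'$ from $\varphi,\eta$ by setting them to zero on $E$. A site with $\eta_z=0$ is decoupled, so $\Phi_s$ does not depend on $\varphi_z$. Hence $H_s(\varphi,\eta')=H_s(\varphi',\eta')$. We interpolate linearly along
\[
(\varphi,\eta)\to(\varphi,\eta'),\qquad(\varphi',\eta')\to(\varphi',1),\qquad(\varphi',1)\to(0,1).
\]
In the first two steps each $\eta_z$ changes by at most $C\rho_z$, by \eqref{eq:rho}. We then use the bounds of Lemma~\ref{lem:onsager} on $\nabla^2\Phi_s$ and $\nabla_\eta\nabla^2\Phi_s$. Since $\Phi_s$ is even, the last step gives
\[
H_s(\varphi',1)-H_s(0,1)=\int_0^1(1-\theta)\,\nabla^4\Phi_s(\theta\varphi',1)[\varphi',\varphi']\dd\theta.
\]
Here $|\varphi'_z||\varphi'_{z'}|\le C(\rho_z+\rho_{z'})$, and Lemma~\ref{lem:onsager} applies again.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:key}]
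Suppose that $(t,\beta)$ is admissible and $t$ is regular. We show that \eqref{eq:regular} holds at time $t$ with $K/2$ in place of $K$.

By symmetry, $\nabla^2F_t(0,1)$ is a kernel invariant under the lattice symmetries. By \eqref{eq:small}, its row sum is $z=1+O(1/d)$. Put $\lambda:=z\hat Q_t$. Taking row sums in \eqref{eq:dyson} at $(\varphi,\eta)=(0,1)$ gives, for $t\ge1$,
\begin{equation}\label{eq:rz}
1-\lambda=z/\chi_t=z(r_t+\eps_t),\qquad\text{so that}\qquad r_t=1/z-\beta.
\end{equation}
For $t>1$, admissibility therefore gives $\lambda\le1-\eps_t/4$. For $t\le1$ the same bound follows from $\hat Q_t=t(\beta-\delta)\le1-\delta/2$. Clearly $\lambda\ge-\frac12$, so Proposition~\ref{prop:resolvent} applies.

Write
\[
\sF=z-(1-\sv)+B+H,
\]
where $B:=\nabla^2F_t(0,1)-z$ has zero row sum, and
\[
H:=\eta\nabla^2(F_t-F_0)(\varphi,\eta)\,\eta-\nabla^2(F_t-F_0)(0,1).
\]
Recall that $F_t-F_0=O_t+\int_0^t\Phi_s\dd s$. The matrix $\nabla^2O_t(0,1)$ is a multiple of the identity, so only $\Phi$ contributes to $B$. Proposition~\ref{prop:resolvent}(iii) and Lemma~\ref{lem:onsager} give
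\[
|GB|_t\le C\int_0^td\,\bar s^3\,d^{-2}\bar s^{-5}\dd s\le C/d.
\]

Now consider $H$. By evenness and \eqref{eq:rho}, we have $|\nabla v(\varphi_x)|\le C\sqrt{\rho_x}$ and $|\nabla^2v(\varphi_x)-\nabla^2v(0)|\le C\rho_x$. The contribution of $O_t$ to $H$ thus has diagonal blocks bounded by $Cd^{-1}(\rho_x+(P\rho)_x)$. Its off-diagonal blocks are bounded by $Cd^{-1}P(x,y)\sqrt{\rho_x\rho_y}$. Parts (ii) and (iv) of Proposition~\ref{prop:resolvent}, with Lemma~\ref{lem:saturate}, give
\[
|GH|_t\le C/d+C\int_0^td^{3/2}\bar s^2\,d^{-2}\bar s^{-5}\dd s\le Cd^{-1/2}.
\]

By Lemma~\ref{lem:kernels}(i), $\sF Q_t=\lambda\sv P+\mathcal E$, where
\[
\mathcal E:=z(1-P)V_t+(1-\sv)(\lambda P-Q_t)+(B+H)Q_t.
\]
Also $|\lambda P-Q_t|_t\le C_0\delta+C/d$. Proposition~\ref{prop:resolvent}(i) and the preceding bounds yield
\[
|G\mathcal E|_t\le C_0\delta+Cd^{-1/2}.
\]
Fix $\delta$ so that $C_0\delta\le1/4$. For large $d$ the right side is at most $1/2$, and hence $|(1-\sF Q_t)^{-1}|_t\le2|G|_t\le C_0\bar t/\delta$.

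By \eqref{eq:small}, $\|\nabla^2F\|_t\le C_0$ for large $d$. By \eqref{eq:dyson},
\[
\Sigma=\nabla^2F+(\nabla^2F)\,\eta\,Q_t(1-\sF Q_t)^{-1}\eta\,\nabla^2F,\qquad J=1-\widetilde Q_t\nabla^2F.
\]
Thus $\|\Sigma\|_t\le C_0\bar t/\delta$ and $\|J\|_t\le C_0$. We fix $K:=2C_0/\delta$, which gives the required improvement. The constants have been chosen in the order $\delta$, $K$, $d_0$.

Time zero is regular, and regularity is a closed condition. For fixed $L$, the matrix $\Sigma$ is Lipschitz in $(t,\beta)$, uniformly in $h$ and $\eta$. So the improved bound extends regularity to a neighbourhood of $(t,\beta)$. By continuity in time, $t$ is regular whenever $(t,\beta)$ is admissible. Part (i) now follows from Lemmas~\ref{lem:cumulants} and~\ref{lem:tame}.

For the remaining parts take $\eta\equiv1$. Let $\mathsf f(\phi)$ be $F_t/n$ evaluated at the constant field $\varphi\equiv\phi e_1$. Constant fields $h$ correspond to constant fields $\varphi$, with
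\[
m=\mathsf f'(\phi),\qquad h=\phi-\hat Q_tm.
\]
Expanding to third order gives $z=\mathsf f''(0)$ and $g_t=-\mathsf f^{(4)}(0)/(24z^4)$. Parts (ii) and (iii) follow from these formulae, \eqref{eq:rz} and \eqref{eq:small}.

For Part (iv), we have $\hat Q_t\ge0$, so $h\ge0$ implies $\phi\ge0$. The function $\mathsf f-f$ is even, and its second and fourth derivatives are $O(1/d)$. With \eqref{eq:single} this gives $m\le z\phi-c(\phi^3\wedge\phi)$. Since $m\le2\phi$ and $m\le\sqrt N$, we have $\phi^3\wedge\phi\ge cm^3$. Therefore
\[
h\ge(1/z-\hat Q_t)m+cm^3=(r_t+\eps_t)m+cm^3.\qedhere
\]
\end{proof}

\section{Bounding the random walk resolvents}\label{sec:rw}
It remains to prove Lemma~\ref{lem:kernels} and Proposition~\ref{prop:resolvent}. We fix $t$ and write $\eps=\eps_t$. Periodisation does not increase $\|\cdot\|_t$, so kernels may be estimated on $\ZZ^d$.

Let $X\in\ZZ^d$ be a sum of $j$ independent steps, each uniform on some pair $\{\pm e_i\}$. The Hessian of $\cosh(\theta|x|)$ is at most $\theta^2\cosh(\theta|x|)$. Each step therefore multiplies $\EE\cosh(\theta|X|)$ by at most $1+\frac12\theta^2e^\theta$. Taking $\theta=2\alpha/\sqrt{\bar t}$ and using $|X|_1\le j$, we obtain
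\begin{equation}\label{eq:moment}
\EE\,w_t(X)^2\le2e^{18\alpha j/\bar t}\le2e^{\eps j/64}.
\end{equation}
Put $A:=1+\eps/4-P$, so that $A^{-1}=\int_0^\infty e^{-\eps u/4}T_u\dd u$. It follows that
\begin{equation}\label{eq:basic}
\|P^j\|_t\le2e^{\eps j/64},\qquad\|T_u\|_t\le2e^{\eps u/32},\qquad\|A^{-1}\|_t\le10/\eps,\qquad\|A^{-1}(1-P)\|_t\le4.
\end{equation}
The first two bounds also hold with $w_t^2$ in place of $w_t$.

\begin{proof}[Proof of Lemma~\ref{lem:kernels}]
Part (i) follows from \eqref{eq:basic} and the identity
\[
P^4T_u=P-(1-P)\Big(P+P^2+P^3+P^4\int_0^uT_{u'}\dd u'\Big).
\]

For Part (ii), write $T_u(0,0)=p(u/d)^d$, where $p$ is the return probability of the rate-one walk on $\ZZ/L\ZZ$. The function $p$ is decreasing, and $p(u)\le\min\{1-ue^{-u},\,Cu^{-1/2}+1/L\}$. So there is an absolute $c>0$ with $p(u)\le(1+u)^{-c}$ for $u\le L^3$. For $cd\ge k$ and $u\le4L^3$, we get
\[
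T_u(0,0)\le(1+u/d)^{-cd}\le(1+cu/k)^{-k}.
\]
We also get $T_u(0,0)\le C_d(u^{-d/2}+L^{-d})$.

Pairing opposite steps gives $P^8(0,0)\le105(2d)^{-4}$. The remaining claims follow from $\|P^4T_u\|_{\max}\le T_u(0,0)$ and the Cauchy--Schwarz bound $\|P^4T_u\|_{\max}^2\le P^8(0,0)\,T_{2u}(0,0)$.
\end{proof}

Let $\tau_x$ denote translation by $x$, and let $\Delta_i:=\tau_{e_i}+\tau_{-e_i}-2$. A \emph{difference} is an operator $D=\tau_{\pm e_i}-1$.

On $\ZZ$, the rate-one heat kernel $q_u(j)=e^{-u}I_j(u)$ decreases in $|j|$ and satisfies $q_u(j-1)-q_u(j+1)=(2j/u)q_u(j)$. Hence on $\ZZ^d$,
\[
|T_u(x+e_i)-T_u(x)|\le\frac{2d}u\big(|x_i|T_u(x)+|x_i+1|T_u(x+e_i)\big).
\]
Since $\sum_xx_i^2T_u(x)=u/d$, the Cauchy--Schwarz inequality gives $\|DT_u\|_t\le C_0\sqrt{d/u}\,e^{\eps u/32}$. Writing $T_u=T_{u/j}^j$, we conclude that for $j\le4$ differences,
\begin{equation}\label{eq:grad}
\|D_1\cdots D_jT_u\|_t\le C_0\big(1\wedge(d/u)^{j/2}\big)e^{\eps u/32}.
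\end{equation}

\begin{lemma}\label{lem:cancel}
\begin{enumerate}
\item If the kernel $k$ is invariant under the lattice symmetries, then
\[
\|A^{-1}(k-\hat k)\|_t\le C_0d\sum_x|k(x)|\,|x|_1^3\,w_t(x).
\]
\item If $\ell\ge1$, $\bar t\ge d\ell$ and $\nu:=\prod_i(1-\ell\Delta_i)^{-1}$, then $\|A^{-1}(1-\nu)\|_t\le C_0\ell d^{3/2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Write $\tau_x=\prod_{j=1}^{|x|_1}(1+D_j)$ along a shortest path. Then
\[
\tau_x-1=\sum_jD_j+\sum_{i<j}D_iD_j+\sum_{i<j<l}D_iD_jD_l\,\tau_{y_l},
\]
where $w_t(y_l)\le w_t(x)$. Since $k$ is symmetric, we may average this identity over the lattice symmetries.

A single difference averages to $P-1$. The square of a difference averages to $2(P-1)+\frac1{2d}\sum_i\Delta_i^2$. A product of differences in distinct coordinates becomes an average of operators $\frac14\Delta_i\Delta_j$. Every term is thus a multiple of $1-P$ or contains three differences. The former are bounded by \eqref{eq:basic}. For the latter, \eqref{eq:grad} gives $\|A^{-1}D_1D_2D_3\|_t\le C_0d$.

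(ii) For $\theta\in[0,1]$ let $\nu_\theta:=\prod_i(1-\theta\ell\Delta_i)^{-1}$. This is the law of a walk whose numbers of steps in the $d$ coordinates are independent geometric variables of mean $2\theta\ell$. Since $\ell\eps\le1/d$, \eqref{eq:moment} shows that $\nu_\theta$ and each of its factors have norm at most $C_0$. Moreover,
\[
\partial_\theta\nu_\theta=\nu_\theta\Big(2d\ell(P-1)+\theta\ell^2\sum_i\Delta_i^2(1-\theta\ell\Delta_i)^{-1}\Big).
\]
Hence $1-\nu=d\ell(1-P)k_0+\ell^2\sum_i\Delta_i^2k_i$, for kernels with $\|k_i\|_t\le C_0$.

Split the integral defining $A^{-1}$ at $u_0$. Below $u_0$ use $\|1-\nu\|_t\le C_0$. Above $u_0$ use this decomposition, with \eqref{eq:basic} and \eqref{eq:grad}. This gives
\[
\|A^{-1}(1-\nu)\|_t\le C_0\big(u_0+d\ell+\ell^2d^3/u_0\big).
\]
Choose $u_0=\ell d^{3/2}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:resolvent}]
Let $\sG:=(A+\rho P)^{-1}=(1+\eps/4-(1-\rho)P)^{-1}$. Comparing Neumann series shows that, entrywise,
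\[
\|G(x,y)\|_\op\le2\sG(x,y),\qquad0\le\sG\le A^{-1}.
\]
The resolvent identity gives $\sG\rho PA^{-1}=A^{-1}-\sG\le A^{-1}$. So the probability kernel $k:=\frac\eps4PA^{-1}$ satisfies $|\sG\rho k|_t\le C_0$.

For any matrix $X\ge0$, Jensen's inequality and $w_t(x+y)\ge w_t(x)/w_t(y)$ give $|Xk|_t\ge|X|_t/\|k\|_t$. Also $\sG A=1-\sG\rho P$. We conclude that
\begin{equation}\label{eq:screen}
|\sG\rho|_t+|\sG A|_t+|\sG(1-P)|_t\le C_0.
\end{equation}

(i) By \eqref{eq:basic} and the Neumann series, $|G|_t\le3/(1-|\lambda|)\le C_0/(1-\lambda)$. By \eqref{eq:rho} and \eqref{eq:screen}, $|G(1-\sv)|_t\le C_0$. The remaining bound follows from
\[
G(1-P)=1-G\big[(1-\lambda)+\lambda(1-\sv)\big]P.
\]
In particular, $|GA|_t\le C_0$.

(iii) If $\bar t\le4\bar s$, use $|G|_t\le C\bar t$. Otherwise $|x|_1^3w_t(x)\le C\bar s^3w_s(x)$, and we combine $|GA|_t\le C_0$ with Lemma~\ref{lem:cancel}(i).

For the other two parts, fix a site $o$. Put $\omega(x):=w_t(x-o)$ and $\xi(x):=\sum_y\|H(x,y)\|_\op w_t(x-y)$. The weighted sum of row $o$ of $GH$ is at most $2[\sG(\xi\omega)](o)$. We use repeatedly that $|(Xu)(o)|\le|X|_t$ whenever $|u|\le\omega$.

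(ii) Here $\xi\omega\le\rho\omega+C_0P(\rho\omega)$. Write $\sG P=\sG-\sG(1-P)$ and apply \eqref{eq:screen}.

(iv) We may assume $\|Y\|_s=1$, so that $\xi\le1$. Put $\gamma:=\alpha/(2\bar s)$ and $\ell:=(2\cosh\gamma-2)^{-1}$, so that $\bar s^2\le\ell\le C\bar s^2$. If $\bar t\le d\ell$, the claim follows from $|G|_t\le C\bar t$.

Suppose then that $\bar t\ge d\ell\ge16\bar s$. On $\ZZ^d$, the kernel $\nu$ of Lemma~\ref{lem:cancel}(ii) is proportional to $e^{-\gamma|x|_1}$. Hence $\nu(x+y)\le e^{\gamma|y|_1}\nu(x)$, also on the torus. Since $w_t\le w_s^{1/4}$ and $e^{\gamma|x|_1}\le w_s(x)^{1/2}$, for every $z$ we have
\[
\sum_{x,y}Y(x,y,z)\,w_t(x-y)\,w_t(x-z)\,e^{\gamma|x-z|_1}\le1.
\]
It follows that $\nu(\xi\omega)\le\nu(\rho\omega)$ pointwise. Therefore
\[
\sG(\xi\omega)\le\sG(\rho\omega)+\sG(1-\nu)\big[(\xi-\rho)\omega\big].
\]
At $o$, the first term is at most $C_0$ by \eqref{eq:screen}. The second is at most $|\sG A|_t\,\|A^{-1}(1-\nu)\|_t\le C_0\ell d^{3/2}$, by Lemma~\ref{lem:cancel}(ii).
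\end{proof}

\appendix
\section{Proof of Proposition~\ref{prop:clt}}
Throughout, $t=L^3$ and $\eta\equiv1$.

\begin{proof}[Proof of Part (i)]
Apply \eqref{eq:duhamel} with $j=2$, for which $q_2=\Sigma\Gamma\Sigma$. Take $t_0:=|x|^{2-2/(d-2)}\ge1$. By Theorem~\ref{thm:key}(i) and Lemma~\ref{lem:kernels}(ii), the entries of $\Sigma_t(0,x)$ are at most
\[
Ct_0e^{-\alpha|x|/\sqrt{t_0}}+C_d\int_{t_0}^{L^3}(s^{-d/2}+L^{-d})\dd s\le C_d|x|^{3-d}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Part (ii)]
We use a martingale embedding, as in \cite{EMZ}. Let $X$ solve \eqref{eq:sde}. The expectation of any observable under $\PP_{s,h}$ solves $\partial_s=\mathrm L_s$. Thus $\PP_{t,h}$ is the average of the product measures $\PP_{0,X_t}$, and we sample $\sigma$ from $\PP_{0,X_t}$ given the path.

The process $M_u:=\sum_xm_{t-u}(X_u)_x$ is a martingale. On an enlarged space it satisfies $\mathrm dM_u=A_u^{1/2}\dd\widetilde B_u$, where $\widetilde B$ is a Brownian motion in $\RR^N$ and
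\[
A_u:=\sum_{x,y}(\Sigma\Gamma\Sigma)_{t-u}(x,y)
\]
is evaluated at $X_u$. Given the path, $S_n$ has mean $M_t$ and covariance $A_*:=\sum_xv(X_t(x))$.

Let $A$ be $A_u$ or $A_*$. By (N1) and Theorem~\ref{thm:key}(i), its gradient in the field is $O^*(1)$ in supremum norm, and hence $O^*(\sqrt n)$ in $\ell^2$. Since $\|\Gamma_s\Sigma_s\|_\op\le C/\bar s$, Gr\"onwall's lemma shows that $X_u$ is an $O^*(1)$-Lipschitz function of $B$, from the Cameron--Martin norm to $\ell^2$. The Gaussian Poincar\'e inequality gives $\EE\|A-\EE A\|=O^*(\sqrt n)$.

For positive semidefinite matrices, $\tr(A^{1/2}-A'^{1/2})^2\le\tr|A-A'|$. Therefore, for an independent standard Gaussian $Z$, the vector $M_t+A_*^{1/2}Z$ is within $O^*(n^{1/4})$ in $L^2$ of
\[
M_0+\int_0^t(\EE A_u)^{1/2}\dd\widetilde B_u+(\EE A_*)^{1/2}Z.
\]
This vector is Gaussian, with the mean and covariance of $S_n$.

It remains to compare $S_n$ with $M_t+A_*^{1/2}Z$, given the path. We use Zaitsev's theorem \cite{Zaitsev}, in the coupling form supplied by Strassen's theorem. It states that for each $\theta>0$, a sum of independent centred vectors in $\RR^N$, each of length at most $2\sqrt N$, can be coupled to the centred Gaussian of the same covariance so that their distance exceeds $\theta$ with probability at most $Ce^{-c\theta}$. Take $\theta=C\log n$, and use the Cauchy--Schwarz inequality on the exceptional event. The conditional Wasserstein distance is then at most $C\log n$, which completes the proof.
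\end{proof}

\end{document}
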